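# The Liouville theorem for the fractional $p$-Laplace Lane–Emden equation in the full subcritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge1$, $0<s<1$, $1<p<\infty$ and $q>0$. We prove that $(-\Delta)^s_pu=u^q$ has a nontrivial nonnegative weak solution in $\mathbb R^n$ if and only if $sp<n$ and $q\ge\frac{np}{n-sp}-1$. No boundedness, decay, symmetry or finite energy is assumed. This proves a conjecture of L. Liu and is the nonlocal counterpart of the Serrin–Zou theorem. The nonexistence result extends to two-sided differential inequalities, and we also obtain universal bounds in arbitrary domains. The main tool is a localized Pohozaev inequality for supersolutions.

## 1. Introduction

Throughout, $n\ge1$, $0<s<1$, $1<p<\infty$ and $p'=p/(p-1)$. We write $a\wedge b=\min\{a,b\}$ and
$$\beta=n+sp,\quad K(z)=|z|^{-\beta},\quad \Phi(t)=|t|^{p-2}t,\quad Dv=v(x)-v(y),\quad d\nu=K(x-y)\,dx\,dy .$$
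For an open set $\Omega\subset\mathbb R^n$, let $\mathcal X(\Omega)$ be the set of measurable $u:\mathbb R^n\to[0,\infty)$ with $u\in W^{s,p}_{\rm loc}(\Omega)$ and $\int u^{p-1}(1+|x|)^{-\beta}dx<\infty$. The operator $L=(-\Delta)^s_p$ is defined by
$$\langle Lu,\phi\rangle=\frac12\iint\Phi(Du)\,D\phi\,d\nu=\iint (Du)_+^{p-1}D\phi\,d\nu,\qquad \phi\in C_c^\infty(\Omega).$$
The tail condition in $\mathcal X(\Omega)$ is what makes this integral converge. Equations and inequalities for $Lu$ are understood in the sense of distributions. For $sp<n$ put
$$q_S=\frac{n(p-1)}{n-sp},\qquad p^*=\frac{np}{n-sp}.$$

### Previous results

Del Pezzo and Quaas [9] proved that the inequality $Lu\ge u^q$ has no positive entire solution for $q<q_S$, and has one for $q>q_S$. The main theorem of Liu [13] states that it has no nontrivial nonnegative weak solution if $sp\ge n$, or if $sp<n$ and $q\le q_S$. Gradient terms and sums of operators are treated in [2, 8].

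Thus $q_S$ cannot be improved for the one-sided inequality. For the equation $Lu=u^q$, Liu conjectured in [13, Remark 1.3(ii)] that nonexistence persists for $q_S<q<p^*-1$.

The corresponding statement is due to Gidas and Spruck [10] for the Laplacian and to Serrin and Zou [18] for the $p$-Laplacian. It is also known for the fractional Laplacian, $p=2$; see [6] and the references there. Recently the Lane–Emden conjecture for systems was proved for the Laplacian [15] and the fractional Laplacian [14], using linear potential representations.

For $s<1$ and $p\ne2$, Pohozaev identities are available for sufficiently regular finite-energy solutions [1], and in bounded domains under a restriction on $s$ [16]. To my knowledge, no Liouville theorem for general entire solutions was known in this case for any $q>q_S$.

### New results

**Theorem 1.** Let $sp<n$, and let
$$p-1<q<p^*-1,\qquad 1\le\Lambda<\frac{p^*}{q+1},\qquad \alpha=\frac{sp}{q-p+1}.$$
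There is $C=C(n,s,p,q,\Lambda)$ with the following property. If $\Omega\subset\mathbb R^n$ is open and $u\in\mathcal X(\Omega)$ satisfies
$$u^q\le Lu\le\Lambda u^q\quad\text{in }\Omega, \tag{1.1}$$
then $u$ has a representative that is continuous in $\Omega$, and
$$u(x)\le C\operatorname{dist}(x,\mathbb R^n\setminus\Omega)^{-\alpha}\qquad(x\in\Omega).$$
In particular, if $\Omega=\mathbb R^n$ then $u\equiv0$.

The constant does not depend on the values of $u$ outside $\Omega$. The case $\Lambda=1$, $\Omega=\mathbb R^n$ is Liu's conjecture. The range of $q$ is optimal:

**Corollary 2.** Let $q>0$. The equation $Lu=u^q$ has a nontrivial solution $u\in\mathcal X(\mathbb R^n)$ if and only if $sp<n$ and $q\ge p^*-1$.

Theorem 1 is deduced from a result for general nonlinearities.

**Theorem 3.** Let $sp<n$. Let $f:[0,\infty)\to[0,\infty)$ be continuous, nondecreasing and positive on $(0,\infty)$, and let $F(t)=\int_0^tf$. Assume that
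$$tf(t)\le\theta F(t)\quad(t>0),\qquad \Lambda\ge1,\qquad \Lambda\theta<p^*.$$
If $u\in\mathcal X(\mathbb R^n)$ is bounded and $f(u)\le Lu\le\Lambda f(u)$ in $\mathbb R^n$, then $u\equiv0$.

Some upper bound on $Lu$ is necessary when $q>q_S$, by [9, 13]. I do not claim that the bound on $\Lambda$ is optimal.

### Method and credit

The Pohozaev multiplier $-x\cdot\nabla u$ has no sign in general. Instead, we slice each superlevel set of $u$ into parallel chords and dilate each chord about its own midpoint. This variation is nonnegative, so it can be tested against a supersolution. At high levels most chords are short, which allows localization with small errors.

The comparison of pairs of chords, the averaging over directions, and the aim of a universal energy bound come from the interval method of [15], as also used in [14]. These ideas are related to continuous Steiner symmetrization [5]. The arguments of [14, 15] act on a bilinear potential energy, which is unavailable for $p\ne2$. Here we work directly with the Gagliardo energy, through the interaction of one superlevel set with the complement of another. The key new estimate is Lemma 3.1, whose errors are controlled by that interaction despite the nonintegrable singularity of $K$.

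The regularization in Section 4 follows ideas of [11, 12], and the final blow-up argument follows [17].

From now on $sp<n$, except in the proof of Corollary 2.

## 2. Preliminaries

A distribution lying between two locally integrable functions is a locally integrable function. So in Theorems 1 and 3 we have $Lu=H$ with $H\in L^1_{\rm loc}$. By mollification, $\langle Lu,\phi\rangle=\int H\phi$ for every bounded $\phi\in W^{s,p}(\mathbb R^n)$ with compact support in the domain.

Since $\alpha(p-1)+sp=\alpha q$, the inequalities (1.1) are invariant under $u\mapsto R^\alpha u(x_0+R\,\cdot)$.

**Lemma 2.1.** Let $q>p-1$ and $u\in\mathcal X(B_4)$. Suppose $Lu=H\ge u^q$ in $B_4$, with $H\in L^1_{\rm loc}$. Then, with $C=C(n,s,p,q)$,
$$|\{u>t\}\cap B_1|\le Ct^{-(q-p+1)}\quad(t\ge1),\qquad \int_{|y|>2}u^{p-1}|y|^{-\beta}dy\le C .$$

*Proof.* We use the discrete Picone inequality (see [3]):
$$\Phi(a-b)\big(\xi^pa^{1-p}-\zeta^pb^{1-p}\big)\le|\xi-\zeta|^p\qquad(a,b>0,\ \xi,\zeta\ge0).$$
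For $a>b$ and $\tau=b/a$, it follows from the convexity inequality $\xi^p\le\tau^{1-p}\zeta^p+(1-\tau)^{1-p}|\xi-\zeta|^p$.

Take $\eta\in C_c^\infty(B_{3/2})$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. Test the equation with $\eta^p(1+u)^{1-p}$. By Picone's inequality, the contribution of $B_2\times B_2$ is at most $C$. For $x\in B_{3/2}$ and $|y|>2$, use $|y|/4\le|x-y|\le2|y|$ and
$$\Phi(u(x)-u(y))\le2u(x)^{p-1}-(u(y)/2)^{p-1}.$$
This gives
$$\int_{B_1}\frac{u^q}{(1+u)^{p-1}}+c\int_{B_1}\frac{dx}{(1+u)^{p-1}}\int_{|y|>2}\frac{u^{p-1}}{|y|^\beta}\,dy\le C .$$
The first term yields the first assertion. Hence $u\le C$ on half of $B_1$, and the second term yields the second assertion. ∎

We use the following results of Cozzi [7, Theorems 2.3 and 2.4]. Suppose $v\in W^{s,p}(\mathbb R^n)$ solves $Lv=G$ in $B_1$, where $|G|\le A(1+|v|^q)$ and $0<q<p^*-1$. Then $v$ is locally bounded and locally Hölder continuous in $B_1$. Moreover, for some $\gamma\in(0,1)$ and $C$ depending only on $n,s,p$,
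$$[v]_{C^\gamma(B_{1/8})}\le C\Big(\|v\|_{L^\infty(B_{1/4})}+\Big(\int_{|y|>1/4}\frac{|v|^{p-1}}{|y|^{\beta}}dy\Big)^{\frac1{p-1}}+\|G\|_{L^\infty(B_{1/4})}^{\frac1{p-1}}\Big).$$

**Lemma 2.2.** Let $p-1<q<p^*-1$ and $u\in\mathcal X(B_4)$. Suppose $Lu=H$ in $B_4$ with $|H|\le A(1+u^q)$. Then $u$ is continuous in $B_1$. If also $u\le A$ in $B_4$ and $\int_{|y|>2}u^{p-1}|y|^{-\beta}dy\le A$, then
$$\|u\|_{C^\gamma(B_{1/8})}+[u]_{W^{s,p}(B_{1/8})}\le C(n,s,p,q,A).$$

*Proof.* Take $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. Then $\chi u\in W^{s,p}(\mathbb R^n)$ solves $L(\chi u)=H+\tilde H$ in $B_1$, where
$$|\tilde H(x)|\le Cu(x)^{p-1}+C\int_{|y|>2}u^{p-1}|y|^{-\beta}dy .$$
Cozzi's results give the continuity and the Hölder bound.

For the seminorm, test with $u\eta^p$, where $0\le\eta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/8}$. Put $\bar\eta=\max\{\eta(x),\eta(y)\}$. Where $Du>0$,
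$$D(u\eta^p)\ge\bar\eta^pDu-p\,u(x)\,\bar\eta^{p-1}|D\eta|.$$
Apply Young's inequality on $B_2\times B_2$, and bound the remaining pairs by the tail hypothesis. ∎

### The weighted energy

Let $\mathcal U$ be the space of bounded, uniformly continuous functions $v$ on $\mathbb R^n$ such that
$$\sup_{z\in\mathbb R^n}\int_{B_1(z)}\int_{\mathbb R^n}|Dv|^p\,d\nu<\infty .$$
It contains the bounded Lipschitz functions and is closed under truncation. By Lemma 2.2, it contains every bounded $u\in\mathcal X(\mathbb R^n)$ with $Lu\in L^\infty(\mathbb R^n)$. Put
$$\psi(x)=e^{-|x|},\qquad E(v)=\iint\psi(x)\,(Dv)_+^p\,d\nu .$$
Then $E(v)<\infty$ for $v\in\mathcal U$.

Let $u,v\in\mathcal U$, and let $\chi_i=\chi(\cdot-i)$, $i\in\mathbb Z^n$, be a smooth partition of unity with $\chi$ compactly supported. Hölder's inequality gives $\iint|Du|^{p-1}|D(v\psi\chi_i)|\,d\nu\le Ce^{-|i|}$. Hence $\langle Lu,v\psi\rangle$ converges absolutely, and it equals $\int Hv\psi$ if $Lu=H\in L^\infty$.

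We shall use
$$D(v\psi)=\psi(x)Dv+v(y)D\psi,\qquad D\psi\le\psi(x)\,(|x-y|\wedge1). \tag{2.1}$$
Since $\int(|z|\wedge1)^pK(z)\,dz<\infty$, Hölder's inequality also gives, for bounded $G\ge0$,
$$\iint\psi(x)G(x)(Dv)_+^{p-1}(|x-y|\wedge1)\,d\nu\le CE(v)^{1/p'}\Big(\int\psi G^p\Big)^{1/p}. \tag{2.2}$$

## 3. An inequality on two parallel lines

Define
$$m(\ell)=\frac{\ell}{1+\ell}\wedge\frac13\quad(0<\ell<\infty),\qquad m(\infty)=\frac13,\qquad g(\ell)=\frac{m(\ell)}{\ell}.$$
The function $m$ is nondecreasing, and it is constant for $\ell\ge1/2$. On $(0,2]$ we have $\frac12\le-g'/g\le2$ almost everywhere, so
$$e^{-2(\ell'-\ell)}\le \frac{g(\ell')}{g(\ell)}\le e^{-(\ell'-\ell)/2}\qquad(0<\ell\le\ell'\le2). \tag{3.1}$$

Let $\psi_1,\psi_2$ be positive integrable functions on $\mathbb R$ whose logarithms are $1$-Lipschitz. For a nonempty open interval $I$, possibly unbounded, put
$$\mu^i_I=\frac{m(|I|)}2\sum_{\xi\in\partial I}\psi_i(\xi)\,\delta_\xi , \tag{3.2}$$
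where the sum runs over the finite endpoints. For an open set $U\subset\mathbb R$, let $\mu_U^i$ be the sum of these measures over the components of $U$. We have
$$\big(1-2(|I|\wedge1)\big)\int_I\psi_i\ \le\ \mu_I^i(\mathbb R)\ \le\ 3\int_I\psi_i . \tag{3.3}$$
The upper bound follows from $(|I|\wedge1)\psi_i(\xi)\le e\int_I\psi_i$. The lower bound is trivial for $|I|>1/2$. For $|I|\le1/2$ it follows from $\mu^i_I(\mathbb R)\ge e^{-2|I|}\int_I\psi_i$.

**Lemma 3.1.** Let $h>0$ and $k(r)=(h^2+r^2)^{-\beta/2}$. Assume $|\log\psi_1-\log\psi_2|\le h$. For every nonempty open interval $I$ and every open set $U\subset\mathbb R$,
$$\begin{aligned}&\int (k*1_{U^c})\,d\mu_I^1-\int(k*1_I)\,d\mu_U^2\\&\qquad\le\int_I\int_{U^c}\psi_1(x)\,k(r)\Big[2-\beta\frac{r^2}{\rho^2}+C(|I|\wedge1)+C(\rho\wedge1)\Big]dy\,dx .\end{aligned} \tag{3.4}$$
Here $r=y-x$, $\rho=\sqrt{h^2+r^2}$, and $C$ depends only on $\beta$.

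*Proof.* All terms are finite, by (3.3) and because $k$ is bounded and integrable.

In Steps 1–3 we assume $|I|\le1$. After a translation, $I=(-b,b)$ with $b\le1/2$. The function $P=k*1_I$ is positive and even. It is nonincreasing on $[0,\infty)$, since $P'(y)=k(y+b)-k(y-b)$.

Let $\omega(y)=\big(1-36(|y|-b)_+\big)_+$ if $h\le1$, and let $\omega\equiv0$ if $h>1$. Thus $\omega$ is supported in $(-1,1)$. Define
$$X(x)=g(2b)\,x\,\psi_1(x),\qquad Y(y)=g(2b)\,y\,\psi_2(y)\,\omega(y).$$

**Step 1.** We claim that for every open interval $J=(c,d)$,
$$\int_J(YP)'\le\int P\,d\mu_J^2 . \tag{3.5}$$
This is trivial if $J=\mathbb R$ or $h>1$. Otherwise, by reflection, we may assume that $c$ is finite and $|c|\le d$. Put $\ell=d-c$, and let $A_\xi=\frac12m(\ell)\psi_2(\xi)$ be the mass at a finite endpoint $\xi$. By (3.1),
$$g(2y)\ge g(2b)\big(1-4(y-b)_+\big)\qquad(0<y\le1). \tag{3.6}$$

First we show that
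$$A_c+Y(c)\ge0. \tag{3.7}$$
Only the case $c<0$, $\omega(c)>0$ needs proof. There (3.6) gives $g(2b)\omega(c)\le g(2|c|)$. Since $2|c|\le\ell$, we get $-Y(c)\le\frac12m(2|c|)\psi_2(c)\le A_c$.

If $d=\infty$ or $\omega(d)=0$, then (3.7) already implies (3.5). So assume $\omega(d)>0$; in particular $d<1$. We show that
$$Y(d)-Y(c)\le A_c+A_d. \tag{3.8}$$
Put $\tau=(d-b)_+$ and $Q=d\psi_2(d)-c\psi_2(c)$. Then $Q\ge0$, because $y\psi_2(y)$ is nondecreasing on $[-1,1]$.

- If $c\ge0$, then $\omega(c)\ge\omega(d)=1-36\tau$. Hence $Y(d)-Y(c)\le g(2b)(1-36\tau)Q$.
- If $c<0$, then $Q\le(1+e^2)d\psi_2(d)\le9d\psi_2(d)$. Hence $Y(d)-Y(c)\le g(2b)\big(Q-36\tau d\psi_2(d)\big)\le g(2b)(1-4\tau)Q$.

In both cases (3.6) gives $Y(d)-Y(c)\le g(2d)Q$.

Let $\bar\psi=\frac12(\psi_2(c)+\psi_2(d))$. The Lipschitz bound on $\log\psi_2$ gives $|\psi_2(d)-\psi_2(c)|\le2\tanh(\ell/2)\bar\psi\le\ell\bar\psi$. As $c+d=2d-\ell\ge0$,
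$$Q=\ell\bar\psi+\frac{c+d}2\big(\psi_2(d)-\psi_2(c)\big)\le\ell\bar\psi\, e^{(2d-\ell)/2}.$$
By (3.1), $g(2d)Q\le g(\ell)\ell\bar\psi=A_c+A_d$. This proves (3.8).

Since $P(c)\ge P(d)\ge0$, (3.7) and (3.8) give
$$(A_c+Y(c))P(c)+(A_d-Y(d))P(d)\ge\big(A_c+Y(c)+A_d-Y(d)\big)P(d)\ge0 .$$
This is (3.5).

**Step 2.** Sum (3.5) over the components of $U$. The function $YP$ is Lipschitz with compact support, so $\int_{\mathbb R}(YP)'=0$. Therefore
$$-\int P\,d\mu_U^2\le\int_{U^c}(YP)'=\int_{U^c}\int_I\big[Y'(y)k(r)+Y(y)k'(r)\big]dx\,dy .$$
Also $\pm X(\pm b)=\mu_I^1(\{\pm b\})$, so
$$\int k(y-\xi)\,d\mu^1_I(\xi)=\int_I\partial_x\big(X(x)k(y-x)\big)\,dx .$$
Hence the left side of (3.4) is at most $\int_I\int_{U^c}W\,dy\,dx$, where
$$W=\big(X'(x)+Y'(y)\big)k(r)+\big(Y(y)-X(x)\big)k'(r).$$

**Step 3.** We estimate $W$ for $x\in I$. Note that $rk'(r)=-\beta r^2\rho^{-2}k(r)$ and $|k'(r)|\le\beta k(r)/\rho$.

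Suppose $\rho\le1$, so that $h\le1$. Then $|x|,|y|\le|I|+\rho$ and $(|y|-b)_+\le\rho$. With absolute constants,
$$g(2b)=1+O(|I|),\qquad(\psi_2\omega)(y)=\psi_1(x)(1+O(\rho)),\qquad|(\psi_2\omega)'(y)|\le C\psi_1(x).$$
It follows that
$$X'(x)+Y'(y)=\psi_1(x)\big(2+O(|I|+\rho)\big)$$
and
$$Y(y)-X(x)=g(2b)\Big[r\psi_1(x)+y\big((\psi_2\omega)(y)-\psi_1(x)\big)\Big]=\psi_1(x)\Big(r+O\big((|I|+\rho)\rho\big)\Big).$$
Thus $W=\psi_1(x)k(r)\big[2-\beta r^2/\rho^2+O(|I|+\rho)\big]$.

Suppose $\rho>1$. Since $Y$ vanishes unless $h\le1$ and $|y|\le1$, we have
$$|X(x)|+|X'(x)|+|Y(y)|+|Y'(y)|\le C\psi_1(x).$$
Thus $|W|\le C\psi_1(x)k(r)$. This proves (3.4) for $|I|\le1$.

**Step 4.** Let $|I|>1$. For each finite endpoint $\xi$, let $I_\xi\subset I$ be the open interval of length $1/2$ adjacent to $\xi$. These intervals are disjoint and $m(|I|)=m(1/2)$. Therefore
$$\mu_I^1\le\sum_\xi\mu^1_{I_\xi},\qquad 1_I\ge\sum_\xi1_{I_\xi}.$$
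So the left side of (3.4) for $I$ is at most the sum of the left sides for the $I_\xi$. By the case already proved, this sum is at most $C\int_I\int_{U^c}\psi_1(x)k(r)\,dy\,dx$. Since $|I|\wedge1=1$, (3.4) follows after enlarging $C$. ∎

## 4. Regularization of supersolutions

In Sections 4 and 5 we assume:

**(S)** $0\le u\in\mathcal U$, $Lu=H\in L^\infty(\mathbb R^n)$ and $H\ge f(u)$, where $f:[0,\infty)\to[0,\infty)$ is continuous and nondecreasing.

For $0<\kappa\le1$ put $K_\kappa(z)=(\kappa^2+|z|^2)^{-\beta/2}$. For bounded $v$ put
$$S_v(x,z)=\tfrac12\big[\Phi(v(x)-v(x+z))+\Phi(v(x)-v(x-z))\big],$$
$$L_\kappa v(x)=\int\Phi(v(x)-v(y))K_\kappa(x-y)\,dy=\int S_v(x,z)K_\kappa(z)\,dz .$$

Recall the elementary bound $|\Phi(A+B)-\Phi(A)|\le C(|A|+|B|)^{p-2}|B|$. If $|z|\le1$ and $|v(x\pm z)-v(x)\mp a\cdot z|\le N|z|^2$, it gives
$$|S_v(x,z)|\le\begin{cases}CN(|a|+N)^{p-2}|z|^p,&p\ge2,\\ CN|a\cdot z|^{p-2}|z|^2,&p<2.\end{cases} \tag{4.1}$$
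For $a\ne0$, the right side is $|z|^p$ times an integrable function of $z/|z|$. Its integral against $K$ over $B_r$ is therefore $O(r^{p-sp})$.

Let $\bar p=\max\{2,p'\}$. For $j\in\mathbb N$ define
$$w_j(x)=\min_{y\in\mathbb R^n}\big\{u(y)+j|x-y|^{\bar p}\big\}.$$

**Lemma 4.1.** Assume (S). The functions $w_j$ are Lipschitz, $0\le w_j\le u$, and $w_j\to u$ uniformly. Moreover:

**(a)** $L_\kappa w_j\ge-C_j$ on $\mathbb R^n$, with $C_j$ independent of $\kappa$.

**(b)** There are numbers $\epsilon_j\to0$ such that, at almost every $x$ with $\nabla w_j(x)\ne0$,
$$\lim_{\kappa\to0}L_\kappa w_j(x)\ge\big(f(w_j(x))-\epsilon_j\big)_+ .$$

**(c)** $E(w_j)\to E(u)$, and $E(w_j\wedge T)\to E(u\wedge T)$ for every $T>0$.

*Proof.* Write $w=w_j$ and $\Gamma(z)=j|z|^{\bar p}$, so that $\Gamma\in C^2$. Given $x$, let $\hat x$ be a minimizer and put $\zeta=x-\hat x$. Then
$$|\zeta|\le r_j:=(\|u\|_\infty/j)^{1/\bar p},\qquad u(\hat x)\le w(x)\le u(x).$$
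This gives the uniform convergence. For all $z$,
$$w(x+z)-w(x)\le\Gamma(\zeta+z)-\Gamma(\zeta), \tag{4.2}$$
$$w(x+z)-w(x)\le u(\hat x+z)-u(\hat x). \tag{4.3}$$
By (4.2), $w$ is Lipschitz and semiconcave, and $\nabla w(x)=\nabla\Gamma(\zeta)$ wherever $w$ is differentiable. In particular,
$$\nabla w\ne0\quad\text{almost everywhere on }\{w<u\}. \tag{4.4}$$

*Proof of (a).* The region $|z|>1$ contributes a bounded amount to $L_\kappa w(x)$. For $|z|\le1$, (4.2) gives $S_w(x,z)\ge S_\Gamma(\zeta,z)$. If $p\ge2$, then $|S_\Gamma(\zeta,z)|\le C_j|z|^p$ by (4.1).

Let $p<2$, so that $\bar p=p'$. If $|z|\ge|\zeta|$, then $|S_\Gamma(\zeta,z)|\le C_j|z|^{p'(p-1)}=C_j|z|^p$. If $|z|<|\zeta|$, apply (4.1) with $a=jp'|\zeta|^{p'-2}\zeta$ and $N=C_j|\zeta|^{p'-2}$. Since $p'-2+(p'-1)(p-2)=0$, we obtain
$$|S_\Gamma(\zeta,z)|\le C_j\Big|\frac{\zeta}{|\zeta|}\cdot z\Big|^{p-2}|z|^2 .$$
In all cases $\int_{B_1}|S_\Gamma(\zeta,z)|K(z)\,dz\le C_j$. This proves (a).

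*Proof of (b).* By Alexandrov's theorem, $w$ has a second-order expansion at almost every point. Let $x$ be such a point, with $a=\nabla w(x)\ne0$. For some $N$,
$$|w(x+z)-w(x)-a\cdot z|\le N|z|^2\qquad(|z|\le1).$$
By (4.1), $S_w(x,\cdot)K$ is integrable, so $L_\kappa w(x)\to\lambda:=\int S_w(x,z)K(z)\,dz$.

It suffices to show that $\lambda\ge f(u(\hat x))$. Indeed, $f(u(\hat x))\ge f(u(x))-\epsilon_j\ge f(w(x))-\epsilon_j$, where $\epsilon_j$ is the modulus of continuity of $f\circ u$ at $r_j$.

Translate so that $\hat x=0$, and suppose $\lambda<f(u(0))$. For $0<r<1$ and $\delta\ge0$ define
$$v_\delta(z)=\begin{cases}u(0)+\delta+a\cdot z-(N+1)|z|^2,&|z|<r,\\ u(z),&|z|\ge r,\end{cases}\qquad G_\delta(y)=\int S_{v_\delta}(y,z)K(z)\,dz .$$
By (4.1) and (4.3),
$$G_0(0)\le O(r^{p-sp})+\int_{|z|\ge r}S_w(x,z)K(z)\,dz .$$
Fix $r$ so small that $G_0(0)<f(u(0))$.

The map $(y,\delta)\mapsto G_\delta(y)$ is continuous at $(0,0)$. To see this, note that $\nabla v_\delta$ stays away from zero near the origin. So (4.1) makes the contribution of small $z$ uniformly small, and dominated convergence handles the rest. Hence we can fix $\delta\in(0,r^2/4)$ so small that $\nabla v_\delta\neq0$ and $G_\delta<f(u)$ on $\overline B_{\sqrt\delta}$.

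By (4.3), $u-v_0\ge|z|^2$ in $B_r$. So $\phi=(v_\delta-u)_+$ is a continuous $W^{s,p}$ function supported in $\overline B_{\sqrt\delta}$, with $\phi(0)=\delta$. We have $\langle Lv_\delta,\phi\rangle=\int G_\delta\phi$. Indeed, this is Fubini's theorem for the kernel $K_\kappa$, and both sides converge as $\kappa\to0$ by dominated convergence and (4.1). Thus
$$\langle Lv_\delta,\phi\rangle<\int f(u)\phi\le\langle Lu,\phi\rangle .$$
But $\big(\Phi(Dv_\delta)-\Phi(Du)\big)D\phi\ge0$ pointwise. This contradiction proves (b).

*Proof of (c).* By dominated convergence, followed by (a), (b), (4.4) and Fatou's lemma,
$$\langle Lw,(u-w)\psi\rangle=\lim_{\kappa\to0}\int(L_\kappa w)(u-w)\psi\ge0 .$$
Expand the left side by (2.1), and use Hölder's inequality and (2.2). This gives
$$E(w)\le E(w)^{1/p'}\big(E(u)^{1/p}+C\|u-w\|_\infty\big).$$
Hence $\limsup E(w_j)\le E(u)$. Fatou's lemma gives $\liminf E(w_j)\ge E(u)$.

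Finally, $(D(w_j\wedge T))_+\le(Dw_j)_+$. So the last assertion follows from the generalized dominated convergence theorem. ∎

## 5. A localized Pohozaev inequality for supersolutions

**Proposition 5.1.** Assume (S), and let $F(t)=\int_0^tf$. Let $T>0$ and $0<\varepsilon<1/4$ satisfy
$$|\{u>T\}\cap B_1(x)|\le\varepsilon^n|B_1|\qquad\text{for all }x\in\mathbb R^n. \tag{5.1}$$
Then, with $C=C(n,s,p)$,
$$(1-4\varepsilon)\int\psi F(u)\le\Big(\frac1{p^*}+C\varepsilon\Big)E(u)+C\varepsilon^{-sp}\int\psi u^p+CT\,E(u)^{1/p'} . \tag{5.2}$$

*Proof.* Fix $j$ and write $w=w_j$.

**Step 1: the test measure.** Fix a unit vector $\sigma$. For $x'\in\sigma^\perp$ and $t>0$, consider the open set
$$U_{t,x'}=\{r\in\mathbb R:\ w(x'+r\sigma)>t\}.$$
Let $\mu_{t,x'}$ be the measure associated with this set by (3.2), using the weight $r\mapsto\psi(x'+r\sigma)$. Regard it as a measure on the line $x'+\mathbb R\sigma$, and put
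$$\mu_t=\int_{\sigma^\perp}\mu_{t,x'}\,dx' .$$
For $n=1$ there is one line and no transverse integration. Measurability in $(t,x')$ follows by labelling each component by the first rational it contains, in a fixed enumeration. The endpoints of the component containing a given rational are semicontinuous in $(t,x')$.

The measure $\mu_t$ is carried by $\{w=t\}$. For $w(x)>t$, let $\ell_\sigma(x,t)=|I|\wedge1$, where $I$ is the component containing $x$ of $\{w>t\}\cap(x+\mathbb R\sigma)$. This function is lower semicontinuous in $(\sigma,x,t)$. By (3.3),
$$\int_{\{w>t\}}\psi(x)\big(1-2\ell_\sigma(x,t)\big)dx\le\mu_t(\mathbb R^n)\le3\int_{\{w>t\}}\psi . \tag{5.3}$$
So $d\mu_t\,dt$ has total mass at most $3\int\psi u$. Define
$$\mathcal I_\kappa=\int_0^\infty\!\!\int L_\kappa w\,d\mu_t\,dt .$$

**Step 2: lower bound.** Let $Z$ be the set of points where the conclusion of Lemma 4.1(b) fails. Then $Z\subset Z_0\cup\{\nabla w=0\}$ with $|Z_0|=0$. Almost every line parallel to $\sigma$ meets $Z_0$ in a set of length zero.

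A Lipschitz function of one variable maps null sets to null sets. It also maps the set where its derivative vanishes to a null set. Hence, for almost every $(t,x')$, the set $\{w=t\}\cap(x'+\mathbb R\sigma)$ does not meet $Z$. So the conclusion of Lemma 4.1(b) holds almost everywhere with respect to $d\mu_t\,dt$.

By Lemma 4.1(a), Fatou's lemma and (5.3),
$$\liminf_{\kappa\to0}\mathcal I_\kappa\ge\int\psi(x)\int_0^{w(x)}f(t)\big(1-2\ell_\sigma(x,t)\big)dt\,dx-3\epsilon_j\int\psi u . \tag{5.4}$$

**Step 3: upper bound.** For $t>0$ we have
$$\Phi(t-w(y))=\int_0^t\Phi'(t-\tau)1_{\{w(y)\le\tau\}}\,d\tau-\int_t^\infty\Phi'(\tau-t)1_{\{w(y)>\tau\}}\,d\tau .$$
For $t\le\|w\|_\infty$, both integrals are bounded by $\|w\|_\infty^{p-1}$. Since $K_\kappa$ is integrable, Fubini's theorem applies when we insert this formula into $\mathcal I_\kappa$. Exchanging the names of $t$ and $\tau$ in the second term gives
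$$\mathcal I_\kappa=\iint_{0<\tau<t}\Phi'(t-\tau)\Big[\int K_\kappa*1_{\{w\le\tau\}}\,d\mu_t-\int K_\kappa*1_{\{w>t\}}\,d\mu_\tau\Big]d\tau\,dt . \tag{5.5}$$

For $x',y'\in\sigma^\perp$, apply Lemma 3.1 to each component $I$ of $U_{t,x'}$, with
$$U=U_{\tau,y'},\quad h^2=\kappa^2+|x'-y'|^2,\quad\psi_1(r)=\psi(x'+r\sigma),\quad\psi_2(r)=\psi(y'+r\sigma).$$
Sum over $I$ and integrate in $x'$ and $y'$. With $\rho^2=\kappa^2+|x-y|^2$, the bracket in (5.5) is at most
$$\int_{\{w>t\}}\int_{\{w\le\tau\}}\psi(x)K_\kappa(x-y)\Big[2-\beta\frac{((x-y)\cdot\sigma)^2}{\rho^2}+C\ell_\sigma(x,t)+C(\rho\wedge1)\Big]dy\,dx .$$

Now integrate in $\tau$, using $\int_{w(y)}^t\Phi'(t-\tau)\,d\tau=(t-w(y))^{p-1}$. Introduce the measure
$$d\pi(x,y,t)=\psi(x)\,(t-w(y))^{p-1}\,1_{\{w(y)<t<w(x)\}}\,dt\,d\nu .$$
It does not depend on $\sigma$, and its total mass is $E(w)/p$. Dominated convergence gives
$$\limsup_{\kappa\to0}\mathcal I_\kappa\le\int\Big[2-\beta\frac{((x-y)\cdot\sigma)^2}{|x-y|^2}+C\ell_\sigma(x,t)+C(|x-y|\wedge1)\Big]d\pi . \tag{5.6}$$

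**Step 4: averaging over directions.** Let $d\sigma$ be the uniform probability measure on the unit sphere, and put $\Theta(x,t)=\int\ell_\sigma(x,t)\,d\sigma\le1$. The first two terms in the bracket of (5.6) have average
$$2-\frac\beta n=\frac{n-sp}{n}=\frac p{p^*}.$$
Combining (5.4) with (5.6) and averaging, we obtain
$$\int\psi\int_0^{w}f(t)(1-2\Theta)\,dt\,dx\le\frac{E(w)}{p^*}+C\int\big(\Theta+(|x-y|\wedge1)\big)d\pi+3\epsilon_j\int\psi u . \tag{5.7}$$

Suppose $T\le t<w(x)$. Let $r(\sigma)$ be the minimum of $1$ and the first exit distance from $\{w>t\}$ along the ray from $x$ in direction $\sigma$. By polar coordinates, $w\le u$ and (5.1),
$$\int r(\sigma)^n\,d\sigma\le\frac{|\{w>t\}\cap B_1(x)|}{|B_1|}\le\varepsilon^n .$$
Since $\ell_\sigma(x,t)\le r(\sigma)+r(-\sigma)$, Jensen's inequality gives $\Theta(x,t)\le2\varepsilon$. So at every level
$$\Theta(x,t)\le2\varepsilon+1_{\{t<T\}} .$$

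The left side of (5.7) is therefore at least $(1-4\varepsilon)\int\psi F(w)-2\int\psi F(w\wedge T)$. On the right side,
$$p\int\Theta\,d\pi\le2\varepsilon E(w)+E(w\wedge T).$$
Splitting at $|x-y|=\varepsilon$ and using $(Dw)_+\le w(x)$, we also get
$$p\int(|x-y|\wedge1)\,d\pi\le\varepsilon E(w)+C\varepsilon^{-sp}\int\psi w^p .$$
Let $j\to\infty$ and use Lemma 4.1(c). This yields
$$(1-4\varepsilon)\int\psi F(u)\le\Big(\frac1{p^*}+C\varepsilon\Big)E(u)+C\varepsilon^{-sp}\int\psi u^p+CE(u\wedge T)+2\int\psi F(u\wedge T). \tag{5.8}$$

**Step 5: the low levels.** Since $f$ is nondecreasing, $F(u\wedge T)\le Tf(u)\le TH$. By (2.1) and (2.2),
$$\int\psi F(u\wedge T)\le T\langle Lu,\psi\rangle\le CT\,E(u)^{1/p'} .$$
Next test $Lu\ge0$ with $(T-u\wedge T)\psi$. Where $Du>0$ we have $0\le D(u\wedge T)\le Du$. So (2.1) and (2.2) give
$$\begin{aligned}E(u\wedge T)&\le\iint\psi(x)(Du)_+^{p-1}D(u\wedge T)\,d\nu\\&\le T\iint\psi(x)(Du)_+^{p-1}(|x-y|\wedge1)\,d\nu\le CT\,E(u)^{1/p'} .\end{aligned}$$
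Inserting these two bounds in (5.8) proves (5.2). ∎

## 6. Proofs of the main results

**Proposition 6.1 (universal energy bound).** Let $u,f,\theta,\Lambda$ satisfy the hypotheses of Theorem 3. Suppose also that $f(u)\ge u^q$ on $\mathbb R^n$ for some $q>p-1$. Then
$$\int\psi\,u^{q+1}\le C(n,s,p,q,\Lambda\theta).$$

*Proof.* Here $H=Lu$ is bounded, so (S) holds by Lemma 2.2. Put $E=E(u)$ and $M=\int\psi uH$. Both are finite, and
$$\int\psi u^{q+1}\le M\le\Lambda\theta\int\psi F(u). \tag{6.1}$$
All constants below are independent of $u$ and $f$.

Testing with $u\psi$ and using (2.1), we find
$$E=M+\iint(Du)_+^{p-1}u(y)\big(\psi(y)-\psi(x)\big)\,d\nu .$$
If $|x-y|\le2$ and $Du>0$, then $u(y)(\psi(y)-\psi(x))\le Cu(x)\psi(x)(|x-y|\wedge1)$. By (2.2), these pairs contribute at most $CE^{1/p'}(\int\psi u^p)^{1/p}$. By Lemma 2.1 centered at $y$, the other pairs contribute at most
$$\int\psi(y)u(y)\int_{|x-y|>2}u(x)^{p-1}K(x-y)\,dx\,dy\le C\int\psi u .$$
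Hölder's inequality and (6.1) now give
$$E\le M+CE^{1/p'}M^{1/(q+1)}+CM^{1/(q+1)} .$$
Since $\frac1{p'}+\frac1{q+1}<1$, Young's inequality shows that, for every $\varepsilon\in(0,1/4)$,
$$E\le(1+\varepsilon)M+C_\varepsilon . \tag{6.2}$$

By Lemma 2.1, condition (5.1) holds for some $T=T(n,s,p,q,\varepsilon)$. Proposition 5.1, (6.1), (6.2) and Young's inequality give
$$\frac{1-4\varepsilon}{\Lambda\theta}M\le\Big(\frac1{p^*}+C\varepsilon\Big)E+C_\varepsilon M^{\frac p{q+1}}+C_\varepsilon E^{1/p'}\le\Big(\frac1{p^*}+C'\varepsilon\Big)M+C'_\varepsilon ,$$
where $C'$ does not depend on $\varepsilon$. Since $\Lambda\theta<p^*$, a sufficiently small $\varepsilon$ gives $M\le C$. ∎

### Proof of Theorem 3

Suppose $u\not\equiv0$. The function $F(t)t^{-\theta}$ is nonincreasing, so $f(t)\ge F(t)/t\ge ct^{\theta-1}$ on $(0,\|u\|_\infty]$. Fix $q$ with
$$\max\{p,\theta\}<q+1<p^* .$$
Then $f(u)\ge c_0u^q$ for some $c_0>0$. Replacing $u$ by $u(\lambda\,\cdot)$ and $f$ by $\lambda^{sp}f$, we may assume $c_0=1$.

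Let $\alpha=sp/(q-p+1)$. For $R>0$ put
$$u_R(x)=R^\alpha u(Rx),\qquad f_R(t)=R^{\alpha q}f(R^{-\alpha}t).$$
These satisfy the hypotheses of Proposition 6.1 with the same $q,\theta,\Lambda$. Changing variables in its conclusion gives
$$\int e^{-|x|/R}u^{q+1}\,dx\le CR^{\,n-\alpha(q+1)} .$$
The inequality $q+1<p^*$ is equivalent to $\alpha(q+1)>n$. Letting $R\to\infty$ gives $u\equiv0$, a contradiction. ∎

### Proof of Theorem 1

Continuity follows from Lemma 2.2 and scaling. It suffices to prove that $u(x)\le Cr^{-\alpha}$ whenever $\overline B_r(x)\subset\Omega$.

Suppose this fails. Then there are solutions $u_k$ of (1.1) in open sets $\Omega_k\supset\overline B_{r_k}(x_k)$ with $r_ku_k(x_k)^{1/\alpha}\to\infty$. Let $y_k$ maximize $(r_k-|x-x_k|)\,u_k(x)^{1/\alpha}$ over $\overline B_{r_k}(x_k)$. Put
$$d_k=r_k-|y_k-x_k|,\qquad\lambda_k=u_k(y_k)^{-1/\alpha},\qquad R_k=\frac{d_k}{2\lambda_k},\qquad v_k(x)=\lambda_k^\alpha u_k(y_k+\lambda_kx).$$
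Then $R_k\to\infty$ and $v_k(0)=1$. In $B_{R_k}$, the function $v_k$ satisfies (1.1) and $v_k\le2^\alpha$.

By Lemma 2.1 and scaling,
$$\int_{|y-x_0|>R}\frac{v_k(y)^{p-1}}{|y-x_0|^{\beta}}\,dy\le CR^{-\alpha q}\qquad\text{whenever }B_{2R}(x_0)\subset B_{R_k}. \tag{6.3}$$
By Lemma 2.2, for each fixed $R$ and all large $k$, the $v_k$ are bounded in $C^\gamma(B_R)\cap W^{s,p}(B_R)$. A subsequence converges locally uniformly to some $v\in W^{s,p}_{\rm loc}(\mathbb R^n)$, with $0\le v\le2^\alpha$ and $v(0)=1$.

Let $\phi\in C_c^\infty(\mathbb R^n)$, and take $R$ with $\operatorname{supp}\phi\subset B_{R/2}$. The functions $\Phi(Dv_k)$ are bounded in $L^{p'}(B_R\times B_R,\nu)$ and converge pointwise. So they converge weakly to $\Phi(Dv)$ in that space.

By (6.3), for large $k$ the pairs outside $B_R\times B_R$ contribute at most $C\|\phi\|_{L^1}(R^{-sp}+R^{-\alpha q})$ in absolute value to $\langle Lv_k,\phi\rangle$. The same bound holds for $v$. Letting $k\to\infty$ and then $R\to\infty$, we get $\langle Lv_k,\phi\rangle\to\langle Lv,\phi\rangle$.

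Thus $v$ is a bounded nontrivial solution of (1.1) in $\mathbb R^n$. This contradicts Theorem 3 with $f(t)=t^q$ and $\theta=q+1$. ∎

### Proof of Corollary 2

If $sp\ge n$ or $q\le p-1$, even the inequality $Lu\ge u^q$ has only the trivial solution, by [13, Theorem 1.2]. If $sp<n$ and $p-1<q<p^*-1$, apply Theorem 1.

Let $q=p^*-1$. The best constant in the fractional Sobolev inequality is attained by a nonnegative function in $L^{p^*}(\mathbb R^n)$ with finite Gagliardo seminorm; see [4]. A multiple of this function solves $Lu=u^q$.

Let $q>p^*-1$, and put $v=|x|^{-\alpha}$ with $\alpha=sp/(q-p+1)$. Now $(\alpha+s)p=\alpha(q+1)<n$. By scaling,
$$\int(Dv)_+^pK(x-y)\,dy=C|x|^{-(\alpha+s)p},$$
which is locally integrable. Hence $v\in\mathcal X(\mathbb R^n)$, and also $v^q\in L^1_{\rm loc}$.

Away from the origin, $v$ is smooth with nonzero gradient. By (4.1) and homogeneity, $Lv=c\,v^q$ in $\mathbb R^n\setminus\{0\}$ for some real $c$, both as a principal value and weakly. The positivity of $c$ is known (see [9, 13]), and we recall the argument. In the principal value integral at a unit vector $e_1$, map $\{|y|>1\}$ into $B_1$ by $y\mapsto y/|y|^2$. This gives
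$$c\ge\int_{B_1}\frac{(|y|^{-\alpha}-1)^{p-1}\,(|y|^{\alpha q-n}-1)}{|e_1-y|^{\beta}}\,dy>0 .$$

Finally, let $\phi,\eta\in C_c^\infty(\mathbb R^n)$ with $\eta=1$ near $0$. As $\delta\to0$,
$$\|\phi\,\eta(\cdot/\delta)\|_{W^{s,p}}^p=O(\delta^{n-sp})\to0 .$$
Testing with $\phi\,(1-\eta(\cdot/\delta))$ therefore shows that $Lv=cv^q$ in all of $\mathbb R^n$. So $u=c^{1/(q-p+1)}v$ is a nontrivial solution. ∎
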